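\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\np}{\mathsf{NP}}
\newcommand{\rp}{\mathsf{RP}}

\title{On the Approximation of Sums of Powers of Principal Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A determinantal point process selects a set $S$ with probability proportional
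to the principal minor $\det A_S$ of a positive semi-definite matrix $A$.
Raising these minors to a power $p$ gives a process with normalizing constant
$Z_p(A)=\sum_S(\det A_S)^p$. This sum is known to be efficiently approximable
for $p\leq 1$, and hard to approximate for $p\geq 10^{10^{13}}$.
We show that the transition occurs exactly at $p=2$.
For every $p>2$ it is $\np$-hard to approximate $Z_p$, even within a factor
exponential in the order of $A$. The proof uses a random Gram matrix resembling the one in the Cholesky reduction of
Koiran and Zouzias.
For every rational $p\leq 2$ we give a fully polynomial randomized
approximation scheme, which also applies to the product of two determinantal
point processes.
\end{abstract}

\section{Introduction}

Let $A$ be a positive semi-definite matrix of order $n$ with rational entries.
For $S\subseteq[n]=\{1,\ldots,n\}$ we denote by $A_S$ the principal submatrix
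indexed by $S$, and we agree that $\det A_\emptyset=1$. Given a fixed exponent
$p>0$, we wish to approximate
$$Z_p(A)=\sum_{S\subseteq[n]}(\det A_S)^p$$
and to draw $S$ with probability $(\det A_S)^p/Z_p(A)$.
If $A$ is the Gram matrix of some vectors, $\det A_S$ is the squared volume
spanned by the vectors in $S$. The distribution therefore favors diverse sets,
and $p$ controls how strongly it does so. For $p=1$ it is a determinantal point
process, and both tasks are easy; in particular $Z_1(A)=\det(\Id+A)$.
For other values of $p$ it is called an \emph{exponentiated} determinantal point
process~\cite{MSJ18}.

The complexity of $Z_p$ is one of the open questions in the monograph of Kulesza
and Taskar~\cite[Section~7.2]{KT12}. Exact computation is
$\#\mathsf{P}$-hard already for $p=2$~\cite{Gurvits05}, so one looks for a
\emph{fully polynomial randomized approximation scheme} (FPRAS). This is an
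algorithm which, with probability at least $3/4$, returns the answer within a
factor $1+\epsilon$ in time polynomial in $1/\epsilon$ and in the input size.
Anari, Liu, Oveis Gharan and Vinzant~\cite{ALOV19} gave such a scheme for
$p\leq1$. For $p=2$, convex relaxations give an approximation within a factor
exponential in $n$~\cite{AO17,SV17}. On the side of lower bounds, Ohsaka and
Matsuoka~\cite{OM20} showed that $\sum_S\det A_S\det B_S\det C_S$ is hard to
approximate when the three matrices are allowed to differ. For a single matrix,
the best inapproximability result that we know of is due to
Ohsaka~\cite{Ohsaka22}. It applies to $p\geq10^{10^{13}}$.

In this paper we close the gap between $1$ and $10^{10^{13}}$.
Unless $\np=\rp$, for rational $p>0$ \emph{the sum $Z_p$ has an FPRAS if and only
if $p\leq2$}.

\subsection*{Positive Results}

Theorem~\ref{fpras} gives a sampler and an FPRAS for
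$\sum_S(\det A_S)^\alpha(\det B_S)^\beta$, where $0<\alpha,\beta\leq1$.
The case $A=B$, $\alpha=\beta=p/2$ covers all $p\leq2$.
We give each factor its own copy of $S$ and charge a penalty $\lambda$ for each
element on which the two copies disagree. The main step, Theorem~\ref{coupling},
shows that all these penalties together cost only a factor $\lambda^{-2}$ in a
Poincar\'e inequality. We can then afford $\lambda=1/(4n)$, and we adjust some
auxiliary weights until the two copies agree half of the time.

Allowing defects and reweighting them goes back to the algorithms for the
permanent~\cite{JS89,JSV04}, and our weights come from a convex program in the
spirit of~\cite{AO17,SV17}. The problem is a weighted relative of counting the
common bases of two matroids, and a sufficiently general algorithm for the latter
would give another route to Theorem~\ref{fpras}. Our main claim is the location
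of the threshold, and we prove both sides of it directly.

\subsection*{Negative Results}

Theorem~\ref{hard} shows that for every $p>2$ there is a constant $c>0$ such
that approximating $Z_p(A)$ within a factor $2^{cn}$ is $\np$-hard. This holds
even for matrices with a bounded number of nonzero entries per row, all taken
from a fixed finite set.

Our construction resembles the \emph{Cholesky reduction} of Koiran and
Zouzias~\cite{KZ11}. They add to the identity a multiple of the signed adjacency
matrix of a random graph. If the multiple is small enough the result is a Gram
matrix, and its principal submatrices of a given size can be controlled all at
once. They use this to study the certification of restricted isometries, where
the quantities of interest are extreme eigenvalues. We need to control
determinants. Our graph is complete bipartite and its signed edge weights come
from a random orthogonal matrix, which places the Gram matrix on the boundary of
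the positive semi-definite cone. Each side of the graph then has principal minor
equal to~$1$. We show that for $p>2$, after a suitable scaling, all other
principal minors together are negligible. The matrix thus behaves like a Boolean
variable. Random bipartite gadgets with two phases play a similar role in
hardness proofs for the hard-core model~\cite{DFJ02,Sly10}.

A heuristic count explains the exponent. There are about $\binom mb^2$ ways to
exchange $b$ vectors between two orthonormal bases of $\RR^m$. For random bases,
the resulting Gram determinant has mean $\binom mb^{-1}$. These sets should
therefore contribute about $\binom mb^{2-p}$.

\subsection*{Organization of the paper}

Sections~\ref{poincare} to~\ref{algo} contain the positive results.
Section~\ref{poincare} proves a Poincar\'e inequality for a single factor,
Section~\ref{glue} shows how it survives the coupling of two elements, and
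Section~\ref{algo} gives the algorithm. In Section~\ref{random} we estimate the
principal minors of our random matrix. Section~\ref{hardness} derives the
hardness result and ends with a table of the results. These last two sections do
not depend on the previous ones. One known computation is reproduced in the
appendix.

\section{A Poincar\'e Inequality for Powers of Principal Minors}
\label{poincare}

A \emph{weight} on a finite set $V$ is a function $\mu:2^V\to(0,\infty)$.
Expectations and variances refer to the probability distribution proportional to
$\mu$. A \emph{tilt} of $\mu$ is a weight of the form $\mu(S)\prod_{j\in S}z_j$,
where all $z_j$ are positive. We write $S+j$ and $S-j$ for insertion and
deletion.

\begin{definition}
Let $\eta=(\eta_j)_{j\in V}$ be a vector of positive numbers. A weight has
property $P(\eta)$ if, under each of its tilts, every function $f:2^V\to\RR$
satisfies
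\begin{equation}\label{P}
\Var f\leq\EE\sum_{j\in S}\eta_j\,\bigl(f(S)-f(S-j)\bigr)^2 .
\end{equation}
When all $\eta_j$ are equal to the same number $t$ we write $P(t)$.
\end{definition}

The following criterion is an instance of the Bochner method for birth and death
chains~\cite{BCDP06,KKO13}. Its proof is in the appendix.

\begin{lemma}\label{bochner}
For $S\subseteq V$, let $\Lambda^S$ be the matrix indexed by $V\setminus S$ with
entries
$$\Lambda^S_{ii}=1,\qquad
\Lambda^S_{ij}=1-\frac{\mu(S+i+j)\,\mu(S)}{\mu(S+i)\,\mu(S+j)}\quad(i\neq j).$$
If all the matrices $\Lambda^S$ are positive semi-definite, $\mu$ has property
$P(1)$.
\end{lemma}

The power series argument in the next proof is borrowed from~\cite{ALOV19}.

\begin{proposition}\label{base}
Let $A,B$ be positive definite of order $n$ and let $0<\alpha,\beta\leq1$.
The weight $\mu(X,Y)=(\det A_X)^\alpha(\det B_Y)^\beta$, defined on two disjoint
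copies of $[n]$, has property $P(1)$.
\end{proposition}

\begin{proof}
The matrices of Lemma~\ref{bochner} are block diagonal, with one block for each
copy. Consider the first block. Let $R$ be the Schur complement of $A_X$ in $A$,
rescaled to have unit diagonal. For distinct $i,j\notin X$ we have
$$\frac{\det A_{X+i+j}\,\det A_X}{\det A_{X+i}\,\det A_{X+j}}=1-R_{ij}^2.$$
Hence the entries of the block, including the diagonal ones, are
$$1-(1-R_{ij}^2)^\alpha=\sum_{k\geq1}(-1)^{k+1}\binom{\alpha}{k}R_{ij}^{2k}.$$
The coefficients of this series are nonnegative since $0<\alpha\leq1$. Each
matrix $(R_{ij}^{2k})$ is positive semi-definite by the Schur product theorem.
The second block is treated in the same way.
\end{proof}

\section{Coupling Two Elements}\label{glue}

Throughout this section $\mu$ is a weight with property $P(\eta)$, and $x,y$ are
two elements of $V$ with $\eta_x=\eta_y=1$. Let $X$ and $Y$ be the indicators of
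the events $x\in S$ and $y\in S$. The pair $(X,Y)$ is in one of four
\emph{states} $\omega\in\{00,10,01,11\}$. We denote by $\mu_\omega$ the total
weight of state $\omega$, and we set
$$\kappa=\frac{\mu_{00}\,\mu_{11}}{\mu_{10}\,\mu_{01}}.$$
Let $\EE_\omega$ and $\Var_\omega$ refer to the law of $W=S\setminus\{x,y\}$
given state $\omega$. For a function $F$ of $W$, define
$$\Gamma F(W)=\sum_{j\in W}\eta_j\bigl(F(W)-F(W-j)\bigr)^2,\qquad
v_\omega(F)=\Var_\omega F-\EE_\omega\Gamma F .$$
Tilting at $x$ and $y$ changes neither $\kappa$ nor the four conditional laws.
Extreme tilts give the following information.

\begin{lemma}\label{local}
We have $\kappa\leq2$. Moreover, for all $F$ and all real numbers $u,u_1,u_2$,
\begin{align}
v_{11}(F)&\leq0,\label{v11}\\
v_{\omega}(F)&\leq2u\,(\EE_{11}F-\EE_{\omega}F)+u^2
\qquad\text{for }\omega\in\{10,01\},\label{v10}\\
v_{00}(F)&\leq2u_1(\EE_{10}F-\EE_{00}F)+2u_2(\EE_{01}F-\EE_{00}F)
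+(u_1+u_2)^2-2\kappa u_1u_2.\label{v00}
\end{align}
\end{lemma}

\begin{proof}
Tilt $\mu$ by factors $z_x,z_y$, and apply~(\ref{P}) to
$f=F-u_1X/\EE X-u_2Y/\EE Y$. The right-hand side is
$\EE\Gamma F+u_1^2/\EE X+u_2^2/\EE Y$. After expanding the variance we obtain
$$\Var F-\EE\Gamma F\leq2u_1\frac{\Cov(F,X)}{\EE X}+2u_2\frac{\Cov(F,Y)}{\EE Y}
+(u_1+u_2)^2-2u_1u_2\frac{\EE XY}{\EE X\,\EE Y}.$$
Note that $\Cov(F,X)/\EE X=\EE[F\mid X=1]-\EE F$, and similarly for $Y$.

Let $z_x,z_y\to0$. The last fraction tends to $\kappa$, and we get~(\ref{v00}).
Taking $u_1=0$, $z_x\to\infty$ and $z_y\to0$ gives~(\ref{v10}) for $\omega=10$.
The case $\omega=01$ is symmetric. Taking $u_1=u_2=0$ and $z_x,z_y\to\infty$
gives~(\ref{v11}). Finally, (\ref{v00}) with $F=0$ and $u_1=u_2=1$ reads
$0\leq4-2\kappa$.
\end{proof}

Let $0<\lambda\leq1$. To \emph{couple} $x$ and $y$ means to multiply $\mu(S)$ by
$\lambda$ whenever $X=Y$. The point of the next theorem is that the coefficients
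of the other elements do not deteriorate, so that it can be applied to many
disjoint pairs in turn.

\begin{theorem}\label{coupling}
The weight obtained by coupling $x$ and $y$ has property $P(\eta')$, where
$\eta'_x=\eta'_y=\lambda^{-2}$ and $\eta'_j=\eta_j$ for all other $j$.
\end{theorem}

\begin{proof}
Coupling commutes with tilting, and all tilts of $\mu$ have property $P(\eta)$.
It is therefore enough to prove~(\ref{P}) for the coupled weight itself. Let
$\pi_{00},\pi_{10},\pi_{01},\pi_{11}$ be its state probabilities, which we
abbreviate as $a,b,c,d$. Then
\begin{equation}\label{ratio}
ad=\lambda^2\kappa\,bc,
\end{equation}
and the conditional laws of $W$ are the same as for $\mu$.

Given $f$, let $f_\omega$ be its restriction to state $\omega$, viewed as a
function of $W$. Set $m_\omega=\EE_\omega f_\omega$ and
$\nu_\omega=\pi_\omega(m_\omega-\EE f)$. The $\nu_\omega$ sum to zero, and the
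variance of the conditional mean is
$$T=\sum_\omega\nu_\omega m_\omega=\sum_\omega\nu_\omega^2/\pi_\omega .$$
Define also
$$g_1=\EE_{11}(f_{11}-f_{10}),\quad g_2=\EE_{11}(f_{11}-f_{01}),\quad
h_1=\EE_{10}(f_{10}-f_{00}),\quad h_2=\EE_{01}(f_{01}-f_{00}).$$
By the law of total variance and Jensen's inequality, it suffices to show that
\begin{equation}\label{goal}
T+\sum_\omega\pi_\omega v_\omega(f_\omega)\leq
\lambda^{-2}\bigl(dg_1^2+dg_2^2+bh_1^2+ch_2^2\bigr).
\end{equation}

We write $\nu$ as a flow on the four edges of the square of states:
$$\nu_{00}=-I_1-I_2,\qquad\nu_{10}=I_1-J_1,\qquad
\nu_{01}=I_2-J_2,\qquad\nu_{11}=J_1+J_2 .$$
These equations leave one degree of freedom: we may add the same number to $I_1$
and $J_1$ while subtracting it from $I_2$ and $J_2$. Set $i_1=I_1/b$ and
$i_2=I_2/c$. The operation just described increases both $J_1-J_2$ and $i_1-i_2$
linearly, so we can choose the flow in such a way that
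\begin{equation}\label{cycle}
J_1-J_2=-\frac{d}{\lambda^2}(i_1-i_2).
\end{equation}
For any choice of the flow we have
$$T=J_1(m_{11}-m_{10})+J_2(m_{11}-m_{01})+I_1(m_{10}-m_{00})+I_2(m_{01}-m_{00}).$$

Apply~(\ref{v10}) with $u=-J_1/b$ and with $u=-J_2/c$, and apply~(\ref{v00})
with $(u_1,u_2)=-(I_1,I_2)/a$. This gives
\begin{align*}
b\,v_{10}(f_{10})&\leq-2J_1(m_{11}-m_{10}-g_1)+J_1^2/b,\\
c\,v_{01}(f_{01})&\leq-2J_2(m_{11}-m_{01}-g_2)+J_2^2/c,\\
a\,v_{00}(f_{00})&\leq-2I_1(m_{10}-m_{00}-h_1)-2I_2(m_{01}-m_{00}-h_2)
+\bigl((I_1+I_2)^2-2\kappa I_1I_2\bigr)/a.
\end{align*}
Together with~(\ref{v11}), these inequalities show that the left-hand side
of~(\ref{goal}) is at most
\begin{equation}\label{middle}
2(J_1g_1+J_2g_2+I_1h_1+I_2h_2)-D,
\end{equation}
where
$$D=T-\frac{J_1^2}{b}-\frac{J_2^2}{c}-\frac{(I_1+I_2)^2-2\kappa I_1I_2}{a}.$$

It remains to bound $D$ from below. Let $J=J_1+J_2$. Substituting
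$T=\sum\nu_\omega^2/\pi_\omega$ and using~(\ref{ratio}), we find
$$D=\frac{J^2}{d}+\frac{2d\,i_1i_2}{\lambda^2}-2i_1J_1-2i_2J_2
+\frac{I_1^2}{b}+\frac{I_2^2}{c}.$$
Set $\sigma=i_1+i_2$ and $\tau=i_1-i_2$. Then $4i_1i_2=\sigma^2-\tau^2$, and
by~(\ref{cycle}) we have $2i_1J_1+2i_2J_2=\sigma J-d\tau^2/\lambda^2$. Hence
$$D=\frac{J^2}{d}-\sigma J+\frac{d\sigma^2}{2\lambda^2}
+\frac{d\tau^2}{2\lambda^2}+\frac{I_1^2}{b}+\frac{I_2^2}{c}.$$
Now $\sigma J\leq J^2/(2d)+d\sigma^2/2$, and
$d\tau^2/\lambda^2=\lambda^2(J_1-J_2)^2/d$ by~(\ref{cycle}). Since $\lambda\leq1$,
$$D\geq\frac{J^2}{2d}+\frac{\lambda^2(J_1-J_2)^2}{2d}+\frac{I_1^2}{b}+\frac{I_2^2}{c}
\geq\lambda^2\left(\frac{J_1^2}{d}+\frac{J_2^2}{d}
+\frac{I_1^2}{b}+\frac{I_2^2}{c}\right).$$
Insert this bound in~(\ref{middle}). We have
$2J_1g_1-\lambda^2J_1^2/d\leq\lambda^{-2}dg_1^2$, and likewise for the three
other pairs of terms. This proves~(\ref{goal}).
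\end{proof}

\section{An Approximation Algorithm}\label{algo}

Fix rational numbers $\alpha,\beta\in(0,1]$ and let
$$Z(A,B)=\sum_{S\subseteq[n]}(\det A_S)^\alpha(\det B_S)^\beta .$$
We write $\poly$ for a quantity bounded by a polynomial in the bit size of the
input. Assume for now that $A$ and $B$ are positive definite. All principal
minors of $A$, $B$ and $B^{-1}$ then lie between $2^{-\poly}$ and $2^{\poly}$.

Set $\lambda=1/(4n)$. We identify sets $X,Y\subseteq[n]$ with their indicator
vectors. For $h\in\RR^n$, consider the weight
$$w_h(X,Y)=(\det A_X)^\alpha\bigl(\det(B^{-1})_Y\bigr)^\beta\;
\lambda^{|\{i\,:\,X_i=Y_i\}|}\;\exp\Bigl(\sum_ih_i(X_i+Y_i-1)\Bigr).$$
A pair $(X,Y)$ is \emph{perfect} if $Y=[n]\setminus X$. By Jacobi's identity on
complementary minors, a perfect pair has weight
$(\det A_X)^\alpha(\det B_X)^\beta/(\det B)^\beta$. Conditionally on perfection,
$X$ therefore has the distribution that we want, whatever the value of $h$.

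\begin{lemma}\label{sample}
One can sample from $w_h$ within total variation distance $\epsilon$ in time
polynomial in the input size, $\norm{h}_\infty$ and $1/\epsilon$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{base} to $A$ and $B^{-1}$, and then Theorem~\ref{coupling}
to the two copies of each $i\in[n]$. It follows that $w_h$ has property
$P(\lambda^{-2})$.

View $(X,Y)$ as a subset $S$ of a set of size $2n$. Consider the continuous-time
chain which deletes each $j\in S$ at rate $1$ and inserts each $j\notin S$ at
rate $w_h(S+j)/w_h(S)$. It is reversible with respect to $w_h$, and its Dirichlet
form is $\EE\sum_{j\in S}(f(S)-f(S-j))^2$. Its spectral gap is thus at least
$\lambda^2$. From any starting point, its distance to equilibrium at time $t$ is
at most $e^{-\lambda^2t}/\sqrt{\pi_{\min}}$, where $\pi_{\min}$ is the smallest
stationary probability. Since $\log(1/\pi_{\min})\leq\poly+2n\norm{h}_\infty$, a
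polynomial value of $t$ suffices.

The insertion rates may be exponentially large, but we can simulate the chain one
jump at a time. The expected number of deletions up to time $t$ is at most $2nt$,
and the number of insertions exceeds the number of deletions by at most $2n$. By
Markov's inequality we may stop after polynomially many jumps. All rates have
polynomially bounded logarithms, so polynomially many bits of precision are
enough for the jump probabilities and the holding times.
\end{proof}

Let $\Phi(h)=\log\sum_{X,Y}w_h(X,Y)$. The gradient of $\Phi$ is the mean of the
vector $(X_i+Y_i-1)_{i\leq n}$, and its Hessian is the covariance matrix of this
vector. In particular the Hessian has norm at most $n$.

\begin{lemma}\label{balanced}
If $\norm{\nabla\Phi(h)}\leq\lambda$, a pair drawn from $w_h$ is perfect with
probability at least $1/2$.
\end{lemma}

\begin{proof}
Fix $i$, and let $a,b,c,d$ be the probabilities that $(X_i,Y_i)$ is equal to
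$00,10,01,11$. By assumption $|d-a|\leq\lambda$. Consider the weight in which all
pairs except the $i$-th one have been coupled. By Theorem~\ref{coupling} it
satisfies the hypotheses of Section~\ref{glue} at that pair. Lemma~\ref{local}
and~(\ref{ratio}) therefore give $ad\leq2\lambda^2bc\leq\lambda^2/2$. Hence
$(a+d)^2=(d-a)^2+4ad\leq3\lambda^2$. The probability that $X_i=Y_i$ for some $i$
is thus at most $2n\lambda=1/2$.
\end{proof}

We find such an $h$ by gradient descent.

\begin{algorithm}[ht]
\caption{}\label{alg}
\begin{algorithmic}[1]
\Procedure{Sample}{$A$, $B$}
\State {\bf Input:} two positive definite matrices of order $n$.
\State Set $h=0$.
\State By averaging samples from $w_h$, compute $g\in[-1,1]^n$ such that
$\norm{g-\nabla\Phi(h)}\leq\lambda/4$.\label{estimate}
\State If $\norm{g}>3\lambda/4$, replace $h$ by $h-g/n$ and return to
line~\ref{estimate}.
\State {\bf Output:} Draw pairs $(X,Y)$ from $w_h$ until one is perfect, and
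return $X$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{fpras}
The sum $Z(A,B)$ has an FPRAS on positive semi-definite rational matrices.
Moreover, one can sample $S$ with probability proportional to
$(\det A_S)^\alpha(\det B_S)^\beta$, within total variation distance $\epsilon$,
in time polynomial in $1/\epsilon$ and in the input size.
\end{theorem}

\begin{proof}
We first reduce to the positive definite case. Adding $\tau\Id$ to $A$ and $B$,
where $0<\tau\leq1$, increases each principal minor by at most $2^{\poly}\tau$.
The terms of $Z(A,B)$ therefore change by at most
$2^{\poly}\tau^{\min(\alpha,\beta)}$ in total. Since $Z(A,B)\geq1$, the effect is
negligible for a suitable $\tau$ of polynomial bit size.

Consider now Algorithm~\ref{alg}, and assume that all its estimates are accurate.
If $\norm{g}>3\lambda/4$ we have $\ip{\nabla\Phi(h)}{g}\geq\frac23\norm{g}^2$.
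From the bound on the Hessian we get
$$\Phi(h-g/n)\leq\Phi(h)-\frac{2\norm{g}^2}{3n}+\frac{\norm{g}^2}{2n}
\leq\Phi(h)-\frac{\lambda^2}{11n}.$$
On the other hand $\Phi(0)\leq\poly$, and
$\Phi(h)\geq\log w_h(\emptyset,[n])\geq-\poly$ for all $h$. The loop thus ends
after polynomially many rounds, and $\norm{h}_\infty$ stays polynomially bounded.
By Lemma~\ref{sample} and Hoeffding's inequality, we can make all the estimates
accurate with probability $1-\epsilon/3$ in polynomial time. At the end of the
loop $\norm{\nabla\Phi(h)}\leq\lambda$. By Lemma~\ref{balanced},
$O(\log(1/\epsilon))$ further draws produce a perfect pair with probability
$1-\epsilon/3$. We make these draws with total error at most $\epsilon/3$. This
gives the sampler.

Counting follows by self-reduction~\cite{JVV86}. The terms with $1\notin S$ form
an instance of order $n-1$. So do the terms with $1\in S$, after we take Schur
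complements and factor out $A_{11}^\alpha B_{11}^\beta$. By sampling we select
one of these two events which has probability at least $1/3$, and we estimate its
probability within a factor $1+\epsilon/(3n)$. We then continue with the
corresponding smaller instance. The entries of all the matrices that arise are
ratios of minors of the input, so their bit size remains polynomial.
\end{proof}

\begin{corollary}\label{easy}
For every rational $p\in(0,2]$, the sum $Z_p$ has an FPRAS.
\end{corollary}

\begin{proof}
Take $A=B$ and $\alpha=\beta=p/2$.
\end{proof}

\begin{remark}
The case $\alpha=\beta=1$ contains the mixed discriminant of positive
semi-definite matrices $K_1,\ldots,K_d$ of order $d$ (compare~\cite{OM20}). This
is the coefficient $\Delta$ of $z_1\cdots z_d$ in $\det(\sum_iz_iK_i)$. Write each
$K_i$ as a sum of polynomially many matrices $vv^T$ with $v$ rational, and let
$A$ be the Gram matrix of all these vectors. Let $B$ be block diagonal, with one
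block for each $K_i$ and all entries of each block equal to $t\geq1$. By the
Cauchy--Binet formula, $Z(A,B)=t^d\Delta+O(2^{\poly}t^{d-1})$. Since $\Delta$ is
either $0$ or at least $2^{-\poly}$, a large enough $t$ yields an FPRAS for
$\Delta$.
\end{remark}

\section{Principal Minors of a Random Gram Matrix}\label{random}

From now on $p>2$ is a fixed real number. Let $m=\ell+5$, let $O$ be an
orthogonal matrix of order $m$, and let $U$ be its upper left $\ell\times\ell$
block. The matrix
$$H=\begin{pmatrix}0&U\\U^T&0\end{pmatrix}$$
is a signed and weighted adjacency matrix of the complete bipartite graph. Since
$\norm{H}\leq1$, the matrix $\Id+H$ is a Gram matrix, as in the Cholesky
reduction of~\cite{KZ11}. Here a factorization is at hand. Let
$e_1^+,\ldots,e_m^+$ be the canonical basis of $\RR^m$, and let
$e_1^-,\ldots,e_m^-$ be the columns of $O$. Then $\Id+H$ is the Gram matrix of
the $2\ell$ vectors $e_i^\pm$ with $i\leq\ell$. We call the ten remaining vectors
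the \emph{ports}. There are five ports of each sign.

For $I,J\subseteq[\ell]$, let $G(I,J)$ be the principal minor of $\Id+H$
corresponding to the vectors $(e_i^+)_{i\in I}$ and $(e_j^-)_{j\in J}$. It is
equal to $1$ if $I$ or $J$ is empty, and to $0$ if $|I|+|J|>m$. The pairs
$([\ell],\emptyset)$ and $(\emptyset,[\ell])$ are called \emph{pure}, of sign $+$
and $-$ respectively. All other pairs are \emph{impure}.

\begin{lemma}\label{moment}
Let $O$ be drawn from the Haar measure, and let $m'=m+2\lceil p\rceil$. If
$|I|=a\geq1$, $|J|=b\geq1$ and $a+b\leq m$, then
$$\EE\,G(I,J)^p\leq\left[\binom{m'-a}{b}\Big/\binom{m'}{b}\right]^p .$$
\end{lemma}

\begin{proof}
Reveal the vectors $(e_j^-)_{j\in J}$ one by one. We have
$G(I,J)=\xi_0\cdots\xi_{b-1}$, where $\xi_i$ is the squared distance from the
$(i+1)$-th vector to the span of the $i$ previous ones and of the $a$ vectors
indexed by $I$. Given the previous ones, this vector is uniform on the unit
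sphere of their orthogonal complement, which has dimension $m-i$. Almost surely,
$\xi_i$ is the squared length of its projection on a given subspace of dimension
$m-a-i$. Its conditional law is therefore
$\mathrm{Beta}(\frac{m-a-i}2,\frac a2)$. With $P=\lceil p\rceil$, the conditional
moment of order $P$ is
$$\prod_{j=0}^{P-1}\frac{m-a-i+2j}{m-i+2j}
\leq\left(\frac{m'-a-i}{m'-i}\right)^P .$$
By Jensen's inequality, the conditional moment of order $p$ is at most
$\bigl(\frac{m'-a-i}{m'-i}\bigr)^p$. It remains to multiply these bounds for
$i=0,\ldots,b-1$.
\end{proof}

If all vectors are scaled by $r$, the contribution of $(I,J)$ to $Z_p$ becomes
$w^{|I|+|J|}G(I,J)^p$, where $w=r^{2p}$. Each pure pair contributes $w^\ell$.

\begin{proposition}\label{gadget}
For every $\epsilon>0$ there are positive integers $\ell,r$ and a rational
orthogonal matrix $O$ such that, with $w=r^{2p}$,
$$\sum_{(I,J)\ \mathrm{impure}}w^{|I|+|J|}\,G(I,J)^p\leq\epsilon\,w^\ell
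\qquad\text{and}\qquad\sum_{i,j>\ell}O_{ij}^2\leq\epsilon .$$
\end{proposition}

\begin{proof}
Let $\theta=(p-2)/2$, which is positive. Define $t>0$ by $(1+t)^p=2^\theta$, and
set $K=(1+1/t)^p$. Fix a constant $\rho\geq2K$ such that
$2(e^{1/\rho}-1)\leq\epsilon/4$. We will let $\ell$ go to infinity, with
$r=\lceil(\rho\ell)^{1/(2p)}\rceil$. Thus
$$\rho\ell\leq w\leq4^p\rho\ell .$$

Draw $O$ from the Haar measure, and let $\Sigma$ be the first sum in the
statement divided by $w^\ell$. We group its terms according to $a=|I|$ and
$b=|J|$. Since $O^T$ has the same law as $O$, at the cost of a factor $2$ we may
assume that $b\leq a$. Set $k=\ell-a-b$. Nonzero terms satisfy $k\geq-5$ and
$b\leq m/2$. For given $b$ and $k$ there are $\binom\ell b\binom\ell{b+k}$ pairs,
and each of them contributes $w^{-k}G(I,J)^p$.

The impure pairs with $b=0$ contribute
$\sum_{k\geq1}\binom\ell kw^{-k}\leq e^{1/\rho}-1$.

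Assume now that $b\geq1$. We have $m'-a=b+k+k_0$, where $k_0=5+2\lceil p\rceil$.
We use the two elementary bounds
$$\binom{b+k+k_0}{b}\leq(1+t)^b(1+1/t)^{k+k_0},\qquad
\binom{m'}{b}\geq(m'/b)^b\geq2^b .$$
The second one shows that $(1+t)^{pb}\leq\binom{m'}b^\theta$.
Lemma~\ref{moment} therefore gives
$$\EE\,G(I,J)^p\leq K^{k+k_0}\binom{m'}{b}^{\theta-p}.$$
Next we compare $\binom\ell{b+k}w^{-k}$ with $\binom\ell b$. For $k\geq0$ their
ratio is at most $(\ell/w)^k\leq\rho^{-k}$. For $-5\leq k<0$ and $\ell\geq15$ we
have $\ell-b\geq\ell/3$, and the ratio is at most
$$\left(\frac{bw}{\ell-b}\right)^{|k|}\leq(3\cdot4^p\rho\,b)^5 .$$
Since $K/\rho\leq1/2$, we can sum over $k$. The pairs with a given $b\geq1$
contribute in expectation at most
$$C\,b^5\binom{\ell}{b}^2\binom{m'}{b}^{\theta-p}
\leq C\,b^5\binom{m'}{b}^{-\theta},$$
where $C$ depends only on $p$ and $\rho$. For each fixed $b\geq1$ this bound
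tends to $0$ as $\ell\to\infty$, and it never exceeds $Cb^52^{-\theta b}$. By
dominated convergence its sum over $b$ tends to $0$. We conclude that
$\EE\Sigma\leq\epsilon/4+o(1)$.

The second sum in the statement has expectation $25/m$. For $\ell$ large enough
there is thus an $O$ for which $\Sigma$ and this sum are both strictly smaller
than $\epsilon$. Both are continuous functions of $O$, and rational matrices are
dense in the orthogonal group.
\end{proof}

\section{Hardness of Approximation}\label{hardness}

A \emph{3SAT-5 formula} is a conjunction of clauses in which each clause contains
three distinct variables and each variable occurs in exactly five clauses. We use
the following form of the PCP theorem~\cite[Proposition~2.1.2]{Feige98}. There is
a constant $\delta>0$ for which it is $\np$-hard to distinguish satisfiable
3SAT-5 formulas from those in which every assignment falsifies at least a
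fraction $\delta$ of the clauses.

Choose an integer $s\geq2$ so large that $Q=(3s^2)^p$ satisfies
$Q^\delta\geq48\cdot12^p$. Apply Proposition~\ref{gadget} with $\epsilon=Q^{-5}$.
Note that $3s^2\epsilon\leq1$ and $15\sqrt\epsilon\leq1/2$. The resulting
$\ell$, $r$ and $O$ depend only on $p$.

Let $\varphi$ be a 3SAT-5 formula with $N$ variables and $M$ clauses, so that
$N=3M/5$. Give each variable its own copy of $\RR^m$, and take the orthogonal sum
of these spaces. To each occurrence of a variable we assign a different port in
the space of that variable. This port has sign $+$ for a positive literal and
sign $-$ for a negative literal. Let $A(\varphi)$ be the Gram matrix of the
following vectors:
\begin{itemize}
\item[(i)] for each variable, the $2\ell$ vectors $re_i^\pm$ with $i\leq\ell$ in
its space;
\item[(ii)] for each clause $C$, the vector $y_C$ equal to $s$ times the sum of
the three ports assigned to its literals.
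\end{itemize}
This matrix is rational and positive semi-definite, of order
$n=2\ell N+M\leq(2\ell+1)M$. Its entries belong to a finite set which depends
only on $p$, and the number of nonzero entries in a row is bounded in terms
of~$p$.

\begin{lemma}\label{yes}
If $\varphi$ is satisfiable then $Z_p(A(\varphi))\geq w^{\ell N}(Q/12^p)^M$.
\end{lemma}

\begin{proof}
Fix a satisfying assignment. For each variable select the pure pair of sign $+$
if it is true, and of sign $-$ if it is false. Let $S_0$ be the set of selected
vectors, and let $S$ consist of $S_0$ and of all the $y_C$. The vectors in $S_0$
are orthogonal, with Gram determinant $r^{2\ell N}$.

For each clause $C$, let $q_C$ be the port of one of its true literals. The $q_C$
are orthonormal, and they are orthogonal to $S_0$. Projecting on their span can
only decrease a Gram determinant, so that
$$\det A(\varphi)_S\geq r^{2\ell N}(\det Y)^2,\qquad
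\text{where }Y_{CC'}=\ip{y_C}{q_{C'}}.$$
Write $Y=s(\Id+E)$. The port of a true literal of $C$ is orthogonal to $q_{C'}$,
unless $C'=C$ and that port is $q_C$. The entries of $E$ therefore come from the
ports of false literals. Such a port has a nonzero inner product with at most
five of the $q_{C'}$. Each of these inner products is an entry $O_{ij}$ with
$i,j>\ell$, and is at most $\sqrt\epsilon$ in absolute value. Every row of $E$
thus has $\ell_1$ norm at most $15\sqrt\epsilon\leq1/2$. All eigenvalues of
$\Id+E$ have modulus at least $1/2$, and $|\det Y|\geq(s/2)^M$. The single set
$S$ contributes at least $w^{\ell N}(s^2/4)^{pM}$ to $Z_p$, which is the claimed
bound.
\end{proof}

\begin{lemma}\label{no}
If every assignment falsifies at least $\delta M$ clauses of $\varphi$, then
$Z_p(A(\varphi))\leq w^{\ell N}(6Q^{1-\delta})^M$.
\end{lemma}

\begin{proof}
Write $S=S_0\cup S_1$, where $S_0$ consists of vectors of type~(i) and $S_1$ of
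vectors of type~(ii). Let $d_C$ be the squared distance from $y_C$ to the span of
$S_0$. By Gram--Schmidt orthogonalization,
$\det A(\varphi)_S\leq\det A(\varphi)_{S_0}\prod_{y_C\in S_1}d_C$. Summing over
$S_1$, we obtain
$$Z_p(A(\varphi))\leq\sum_{S_0}\bigl(\det A(\varphi)_{S_0}\bigr)^p
\prod_C(1+d_C^{\,p}).$$

The set $S_0$ determines a pair $(I,J)$ for each variable. Label the variable
true if this pair is pure of sign $+$, false if it is pure of sign $-$, and $*$
if it is impure. We call a clause \emph{dead} if none of its variables is labeled
$*$ and its three literals are false. We always have
$d_C\leq\norm{y_C}^2=3s^2$, so that $1+d_C^{\,p}\leq2Q$. Consider a port of a
dead clause. In its space, $S_0$ spans the first $\ell$ vectors of the basis of
opposite sign. By the second inequality of Proposition~\ref{gadget}, the port is
at squared distance at most $\epsilon$ from this span. For a dead clause we thus
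have $d_C\leq3s^2\epsilon\leq1$ and $1+d_C^{\,p}\leq2$.

Fix a labeling with $j$ stars, and extend it arbitrarily to an assignment. This
assignment falsifies at least $\delta M$ clauses, and at most $5j$ of them contain
a starred variable. The others are dead. Hence
$$\prod_C(1+d_C^{\,p})\leq2^MQ^{(1-\delta)M+5j}.$$
The minor $\det A(\varphi)_{S_0}$ is a product over the variables. By the first
inequality of Proposition~\ref{gadget}, the sum of its $p$-th powers over all
$S_0$ with the given labeling is at most $\epsilon^jw^{\ell N}$. Since
$\epsilon=Q^{-5}$, each labeling contributes at most
$w^{\ell N}2^MQ^{(1-\delta)M}$. There are $3^N\leq3^M$ labelings.
\end{proof}

\begin{theorem}\label{hard}
For every real $p>2$ there is a constant $c>0$ such that it is $\np$-hard to
approximate $Z_p(A)$ within a factor $2^{cn}$, for rational positive
semi-definite matrices $A$ of order $n$.

This remains true if the entries of $A$ belong to a finite set, and the number of
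nonzero entries per row is at most a constant, both depending only on $p$.
\end{theorem}

\begin{proof}
Since $N=3M/5$, the bounds of Lemmas~\ref{yes} and~\ref{no} are of the form
$u_1^M$ and $u_0^M$ for two constants $u_1,u_0$. By the choice of $s$ we have
$u_1/u_0=Q^\delta/(6\cdot12^p)\geq8$. Fix a rational number $u$ such that
$2u_0<u<u_1/2$, and set $c=1/(2\ell+1)$. Then $2^{cn}\leq2^M$. An approximation of
$Z_p(A(\varphi))$ within this factor is larger than $u^M$ in the case of
Lemma~\ref{yes}, and smaller than $u^M$ in the case of Lemma~\ref{no}.
\end{proof}

\begin{corollary}\label{threshold}
Assume that $\np\neq\rp$ and let $p>0$ be rational. Then $Z_p$ has an FPRAS if
and only if $p\leq2$. The same threshold holds for sampling within total
variation distance $\epsilon$ in time polynomial in $1/\epsilon$ and in the input
size.
\end{corollary}

\begin{proof}
For $p\leq2$ both algorithms are given by Theorem~\ref{fpras}. For $p>2$, an FPRAS
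would put $\np$ in $\mathsf{BPP}$ by Theorem~\ref{hard}, and this implies
$\np=\rp$. A sampler would give an FPRAS by the self-reduction in the proof of
Theorem~\ref{fpras}, which is valid for any exponent.
\end{proof}

We have made no attempt to optimize the running time in Theorem~\ref{fpras} or the
constant $c$ in Theorem~\ref{hard}. The latter depends on the constant $\delta$ of
the PCP theorem and is very small. Table~\ref{summary} compares our results with
the earlier ones.

\begin{table}[ht]
\small
\begin{center}
\begin{tabular}{|c|l|l|}
\hline
\textbf{Exponent}&\textbf{Approximation of $Z_p$}&\textbf{Reference}\\
\hline\hline
$0<p\leq1$&FPRAS&\cite{ALOV19}\\
\hline
$p=2$&within a factor $2^{O(n)}$&\cite{AO17,SV17}\\
\hline
$p\geq10^{10^{13}}$&$\np$-hard within a factor $2^{\Omega(n)}$&\cite{Ohsaka22}\\
\hline\hline
$0<p\leq2$&FPRAS&Corollary~\ref{easy}\\
\hline
$p>2$&$\np$-hard within a factor $2^{\Omega(n)}$&Theorem~\ref{hard}\\
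\hline
\end{tabular}
\caption{The complexity of approximating $Z_p(A)$ for a positive semi-definite
matrix of order $n$. The implied constants may depend on $p$.}
\label{summary}
\end{center}
\end{table}

\section*{Appendix}

\paragraph{Proof of Lemma~\ref{bochner}.}
Tilting does not change the matrices $\Lambda^S$, so it is enough to
prove~(\ref{P}) for $\mu$ itself. We normalize $\mu$ to have total mass $1$. For
$i\notin S$, set $r_i(S)=\mu(S+i)/\mu(S)$ and $g_i(S)=f(S+i)-f(S)$. Consider the
chain which deletes elements at rate $1$ and inserts $i$ at rate $r_i(S)$. Its
generator is $Lf=f^\uparrow-f^\downarrow$, where
$$f^\uparrow(S)=\sum_{i\notin S}r_i(S)g_i(S),\qquad
f^\downarrow(S)=\sum_{j\in S}g_j(S-j).$$
The chain is irreducible and reversible, with Dirichlet form
$\mathcal E(f)=-\EE[fLf]=\EE\sum_{j\in S}g_j(S-j)^2$.

In the sums below, $i$ and $j$ range over $V\setminus S$, and $r_i$, $g_i$ are
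evaluated at $S$. For $i\neq j$ let $\Delta_{ij}=g_i(S+j)-g_i(S)$, which is
symmetric in $i$ and $j$. Reindexing the sums gives
\begin{align*}
\EE(f^\uparrow)^2&=\sum_S\mu(S)\sum_{i,j}r_ir_jg_ig_j,\\
\EE(f^\downarrow)^2&=\mathcal E(f)
+\sum_S\sum_{i\neq j}\mu(S+i+j)(g_i+\Delta_{ij})(g_j+\Delta_{ij}),\\
\EE f^\uparrow f^\downarrow&=\sum_S\sum_{i\neq j}\mu(S+i+j)(g_i+\Delta_{ij})\,g_j .
\end{align*}
We symmetrize the last sum in $i$ and $j$, and we use the identity
$\mu(S+i+j)=\mu(S)r_ir_j(1-\Lambda^S_{ij})$. This yields
$$\EE(Lf)^2=\mathcal E(f)+\sum_S\mu(S)\sum_{i,j}\Lambda^S_{ij}(r_ig_i)(r_jg_j)
+\sum_S\sum_{i\neq j}\mu(S+i+j)\Delta_{ij}^2\;\geq\;\mathcal E(f).$$
Applied to an eigenfunction, this shows that each eigenvalue $\gamma$ of $-L$
satisfies $\gamma^2\geq\gamma$. All nonzero eigenvalues are therefore at least
$1$, which means that $\Var f\leq\mathcal E(f)$ for all $f$. \qed

\end{document}
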